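\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\WP}{{\rm WP}}
\newcommand{\KSB}{{\rm KSB}}
\newcommand{\FS}{{\rm FS}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vp}{\varphi}
\newcommand{\dbar}{\bar\partial}

\title[The Weil-Petersson potential and completion]{Optimal continuity of the Weil-Petersson potential and the Weil-Petersson completion}
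\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Weil-Petersson potential has modulus of continuity $1/|\log r|$ on every component of the KSB moduli space, smoothable or not. This modulus is optimal in every dimension. We deduce that Masur's upper bound for the Weil-Petersson metric holds for all stable degenerations of canonically polarized manifolds. We then show that each component of the moduli space of such manifolds has finite diameter, and that its metric completion is the normalization of its KSB compactification. This proves a conjecture of Song, Sturm and Wang, up to a normalization which is necessary at points with several branches.
\end{abstract}

\maketitle

\section{Introduction}

On the moduli space $\cM_g$ of curves, the Weil-Petersson metric $\omega_\WP$ is well understood near the Deligne-Mumford boundary. Masur \cite{Ma} showed that in the direction of a plumbing parameter $t$ it is comparable to $|dt|^2/(|t|^2|\log|t||^3)$. The diameter is therefore finite, and the completion is $\Mb_g$. Wolpert \cite{W} proved that $\omega_\WP$ has continuous local potentials on $\Mb_g$.

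In dimension $n$, let $\Mb_\KSB$ be the reduced moduli space of stable varieties of a fixed volume. It is projective, and its CM $\mathbb Q$-line bundle is ample \cite{K3,PX}. Berman and Guenancia \cite{BG} constructed a K\"ahler-Einstein metric on every stable variety. The Deligne pairing of these metrics is a hermitian metric
$$h_\WP=h_\FS\,e^{-\vp_\WP}$$
on the CM bundle, where $h_\FS$ is a Fubini-Study metric. Over the locus of manifolds, its curvature is a constant multiple of $\omega_\WP$ \cite{Sch}. Song, Sturm and Wang proved that $\vp_\WP$ is bounded \cite{SSW1} and continuous \cite{SSW2} on the closure of this locus, as Berman and Guenancia had conjectured. Their proof gives no modulus of continuity, and they asked whether continuity persists on components whose general member is singular.

We write $\dist$ for the distance induced by a projective embedding, and put
$$\varpi(r)=1/\log(e+r^{-1}).$$
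Our main result holds on all components.

\begin{theorem}\label{main}
There is $C>0$ such that for all $a,b\in\Mb_\KSB$,
$$|\vp_\WP(a)-\vp_\WP(b)|\le C\,\varpi(\dist(a,b)).$$
In every dimension there are moduli spaces for which $\varpi$ cannot be replaced by a function which is $o(\varpi)$ at $0$.
\end{theorem}

On components with no smooth member this is a statement about $h_\WP$ only. We do not address the positivity of its curvature there.

\begin{definition}
A \emph{stable family} is a flat projective morphism $\pi:\cX\to B$ with semi-log canonical fibres $X_t$ of pure dimension $n$, such that some $\omega^{[m]}_{\cX/B}$ is a relatively ample line bundle compatible with base change. We do not require any fibre to be smooth.
\end{definition}

Theorem \ref{main} leads to a pointwise bound for the metric itself.

\begin{theorem}\label{main2}
Let $\pi:\cX\to B$ be a stable family over a smooth variety, and suppose that $\pi$ is smooth outside a simple normal crossing divisor $D$. Near a point where $D=\{t_1\cdots t_k=0\}$,
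$$\omega_\WP\le C\Big(\sum_{j\le k}\frac{\sqrt{-1}\,dt_j\wedge d\bar t_j}{|t_j|^2\,|\log|t_j||^3}+\sum_{j>k}\sqrt{-1}\,dt_j\wedge d\bar t_j\Big).$$
\end{theorem}

For $n>1$, estimates of this kind were proved by Tian \cite{Ti} and Ruan \cite{R1,R2} for one-parameter degenerations with normal crossing or toroidal singularities. Theorem \ref{main2} allows arbitrary stable limits and any number of parameters.

Now let $\Mb$ be an irreducible component of $\Mb_\KSB$ whose general member is smooth, and let $\Mb^\nu$ be its normalization. Let $\cM^\circ\subset\Mb$ be any smooth dense Zariski open set on which $\omega_\WP$ is a K\"ahler metric, and let $d_\WP$ be its length metric. It is conjectured in \cite{SSW1,SSW2} that $\cM^\circ$ has finite diameter and that its completion is the KSB compactification.

\begin{theorem}\label{main3}
The identity of $\cM^\circ$ extends to a homeomorphism from $\Mb^\nu$ onto the metric completion of $(\cM^\circ,d_\WP)$, and on $\Mb^\nu$
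$$d_\WP(a,b)\le C\,\varpi(\dist(a,b))^{1/2}.$$
In particular $\cM^\circ$ has finite diameter.
\end{theorem}

Thus the natural map from the completion to $\Mb$ is a homeomorphism exactly when $\Mb$ is unibranch. The exponent $1/2$ is attained on $\Mb_g$.

The main analytic input is a two-sided estimate for the K\"ahler-Einstein potential along the nodes, uniform in families (Proposition \ref{C0}). Lower bounds with larger coefficients were obtained in \cite{DGG,SSW2}. On a fixed variety, the cusp behaviour at general points of the double locus is due to Guenancia and Wu \cite{GW}. Tang \cite{Ta} has recently proved refined lower bounds, and upper bounds under assumptions on the resolution. We borrow from \cite{DGG} the idea of correcting a log-log barrier by Ko\l odziej's theorem. The passage from the potential to the metric rests on the curvature formula of Schumacher \cite{Sch} and To-Yeung \cite{TY}.

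The paper is arranged as follows. Section 2 presents a stable family as a family of branched covers of $\PP^n$. Section 3 contains the $C^0$-estimate, and Section 4 bounds the mass of level sets. Section 5 compares two nearby fibres. The three theorems are proved in Sections 6, 7 and 8.

\section{Stable families and finite projections}

This section fixes the notation and describes the local structure of a general projection. We write $dd^c=\sqrt{-1}\partial\dbar$. The positive constants $C$ and $c$ do not depend on the fibre.

We often use the \L ojasiewicz inequality \cite[\S2.6]{BCR}: if $f,g\ge0$ are continuous semialgebraic functions on a compact set and $f^{-1}(0)\subset g^{-1}(0)$, then $g\le Cf^c$.

\begin{lemma}\label{descent}
Let $f:B\to M$ be a continuous semialgebraic surjection of compact sets, and let $g$ map $M$ to a metric space. If $g\circ f$ has modulus of continuity $C\varpi^\alpha$, then so does $g$, with another constant.
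\end{lemma}

\begin{proof}
By \L ojasiewicz, $(a,b)\in B\times B$ is within $C\dist(f(a),f(b))^c$ of a pair $(a',b')$ with $f(a')=f(b')$. Also $\varpi(Cr^c)\le C'\varpi(r)$.
\end{proof}

Let $\pi:\cX\to B$ be a stable family over a smooth variety, and let $t_0\in B$. We shrink $B$ freely, and all estimates are for $t$ in a small closed ball around $t_0$. Choose $m$ so that $L=\omega_{\cX/B}^{[m]}$ is the cube of a relatively very ample bundle and $\pi_*L$ is free and commutes with base change. Then $L$ embeds $\cX$ in $B\times\PP^N$. Let $S\subset\cX$ be the union of the singular loci of the fibres.

A \emph{projection} is a finite map $p:\cX\to B\times\PP^n$ given by linear forms $s_0,\dots,s_n$ without common zero on $X_{t_0}$. Put
$$\Omega=\Big(\sum|s_i|^2\Big)^{1/m},\qquad\chi=dd^c\log\Omega=\tfrac1m\,p^*\omega_\FS,\qquad\chi_u=\chi+dd^cu .$$
Thus $\Omega$ restricts to a volume form $\Omega_t$ on $X_t\setminus S$. We use it to measure sections of powers of $L$. We do not distinguish objects on $\PP^n$ from their pullbacks. The volume $V=\int_{X_t}\chi^n$ is constant.

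Since $\cX$ is $S_2$, the map $p$ is flat outside codimension two. Its discriminant therefore extends to a homogeneous polynomial $\Delta(t,x)$ in $x\in\C^{n+1}$, and $\Delta(t,\cdot)\not\equiv0$. By purity of the branch locus, $p$ is \'etale exactly over $\{\Delta\ne0\}$. The Jacobian of $p$ gives a section $J$ of a power of $L$ with $\chi^n=|J|^{2/m}\Omega$, and $J$ vanishes only over $\{\Delta=0\}$.

A \emph{weight} of a closed subset $Y\subset\cX$ is a function $y=\ell-\log\sum|g_j|^2$. Here the $g_j$ are sections of a power of $L$ which cut out $Y$, and $\ell$ is a constant so large that $y\geq2$. By \L ojasiewicz, $Y\subset Y'$ implies $y\le Cy'$. The maximum and minimum of two weights are comparable to weights of the union and intersection. On the fibres, $-y$ is $\kappa\chi$-psh for some $\kappa$, and
\begin{equation}\label{hess}
dd^c(-\log y)=\frac{dd^c(-y)}{y}+d\log y\wedge d^c\log y\ \ge\ -\frac\kappa y\,\chi+d\log y\wedge d^c\log y .
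\end{equation}
Increasing $\ell$ changes $\log y$ by a bounded amount. So we may always assume that a given sum $-\sum A_j\log y_j$, with $A_j\geq0$, is $\frac14\chi$-psh. We let
$$y_0=\ell-\log|\Delta|^2,\qquad y_1=\text{a weight of }S.$$
Then $y_1\le Cy_0$ and $\Omega\le e^{Cy_0}\chi^n$.

Pluripotential theory on $X_t$ is done on a resolution of its normalization, where $\chi$ is semipositive and big on each component. Let $\cE^1$ be the class of $\chi$-psh functions for which the energy
$$E_t(u)=\frac1{n+1}\sum_{j=0}^n\int_{X_t}u\,\chi_u^j\wedge\chi^{n-j}$$
is finite. It contains the sums $-\sum A_j\log y_j$ above, because their sublevel sets have exponentially small capacity \cite[Lemma 2.9]{BBGZ}. For $u,v\in\cE^1$ we have \cite{BEGZ,BBGZ}
\begin{gather}
E_t(u)-E_t(v)=\frac1{n+1}\sum_j\int(u-v)\chi_u^j\wedge\chi_v^{n-j}\le\int(u-v)\chi_v^n,\label{concave}\\
\int_{\{u<v\}}\chi_v^n\le\int_{\{u<v\}}\chi_u^n .\label{comp}
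\end{gather}
By \cite{BG} there is a unique $\vp_t\in\cE^1$ with $\chi_{\vp_t}^n=e^{\vp_t}\Omega_t$. It is smooth off $S$, where $\chi_{\vp_t}$ is the K\"ahler-Einstein metric. By \eqref{comp},
\begin{equation}\label{sub}
u\in\cE^1,\quad\chi_u^n\ge e^u\Omega_t\quad\Longrightarrow\quad u\le\vp_t .
\end{equation}
Define
$$\psi(t)=E_t(\vp_t),\qquad\cF_t(u)=E_t(u)-\int e^u\Omega_t+V.$$
From \eqref{concave} and the inequality $e^x-1-x\ge(e^{x/2}-1)^2$ we get
\begin{equation}\label{var}
\psi(t)-\cF_t(u)\ge\int(e^{u/2}-e^{\vp_t/2})^2\,\Omega_t\qquad(u\in\cE^1).
\end{equation}

The next lemma identifies two nearby fibres away from the branch locus. Its last assertion is a H\"older version of the continuity of fibre integrals (compare \cite{Mo}).

\begin{lemma}\label{transport}
Let $R\ge1$ and $U_R=\{x\in\PP^n:y_0(s,x)<R\}$. There is $C_0$ such that, if $|s-t|\le e^{-C_0R}$, there is a biholomorphism $\Phi:X_t\cap p^{-1}U_R\to X_s\cap p^{-1}U_R$ over $U_R$ with
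$$|\log(\Phi^*\Omega_s/\Omega_t)|+\|\log y_1\circ\Phi-\log y_1\|_{C^2(\chi)}\le e^{C_0R}|s-t| .$$
Moreover, every $(n,n)$-form $\alpha$ on a fixed neighbourhood of $X_{t_0}$ in $\PP^N$ satisfies
\begin{equation}\label{holder}
\Big|\int_{X_s}\alpha-\int_{X_t}\alpha\Big|\le C\|\alpha\|_{C^1}|s-t|^c .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in U_R$, the polynomial $\Delta$ has no zero on a polydisc of radius $ce^{-R}$ around $(s,x)$. On this polydisc the branches of $p^{-1}$ are bounded holomorphic maps, and $\Phi$ is defined by following them from $t$ to $s$. By the Cauchy estimates, $\Phi$ is within $e^{CR}|s-t|$ of the inclusion in $C^2$. The functions $|J|^2$ and $e^{-y_1}$ are restrictions of smooth functions and are at least $e^{-CR}$ over $U_R$. This gives the first claim.

Choose finitely many projections $p_i$ with $\omega_{\FS,\PP^N}^n\le C\sum p_i^*\omega_\FS^n$ on the fibres. The norm of $\Delta\circ p$ under $p_i$ is a nonzero polynomial on $\PP^n$, continuous in $t$, and it is $O(e^{-R/2})$ on $p_i\{y_0\geq R-1\}$. A polynomial $a$ of bounded degree satisfies
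\begin{equation}\label{remez}
\operatorname{vol}\{|a|<e^{-r}\sup|a|\}\le Ce^{-cr}.
\end{equation}
So the parts of $X_s$ and $X_t$ outside $p^{-1}U_R$ have volume at most $Ce^{-cR}$. The left side of \eqref{holder} is thus at most $C\|\alpha\|_{C^1}(e^{CR}|s-t|+e^{-cR})$. Take $R$ to be a small multiple of $|\log|s-t||$.
\end{proof}

Write $x=(z,\zeta)\in\C^n\times\C$, and let $q:\PP^n\dashrightarrow\PP^{n-1}$ be the map $[x]\mapsto[z]$.

\begin{lemma}\label{normal}
There are a projection $p$ and a projective birational map $B'\to B$, with $B'$ smooth, such that the following holds near each point of $B'$ over $t_0$. We denote that point by $t_0$ again.

The polynomial $\Delta$ is monic in $\zeta$, of degree $d\ge3$. There is a polynomial $\sigma(t,z)$, homogeneous in $z$, with $\sigma(t_0,\cdot)\not\equiv0$ and the following property. Over a point where $\Delta=0$ and $\sigma\ne0$, the map $p$ fails to be \'etale at exactly one point. Near that point, in affine coordinates, $\cX$ is given by
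$$w^2=\zeta-a(t,z)\qquad\text{or}\qquad w^2=(\zeta-a(t,z))^2-\tau(t,z).$$
The right side is $\Delta$ times a unit. The function $\tau$ is either zero or a unit times a monomial in the equations $t_1,\dots,t_k$ of a fixed simple normal crossing divisor on $B'$.
\end{lemma}

\begin{proof}
Outside codimension two, $X_{t_0}$ is smooth or has double normal crossings. So for general $s_2,\dots,s_n$, the curve $X_{t_0}\cap\{s_2=\dots=s_n=0\}$ is nodal. Since $L$ separates subschemes of length four, a dimension count shows that a general pencil $(s_0,s_1)$ on this curve has at most one nonreduced point in each member, and that this point has length two. Let $\mathfrak l\subset\PP^n$ be the image line. On $\mathfrak l$, the polynomial $\Delta(t_0,\cdot)$ has only simple and double roots, and $d\ge3$ by the Hurwitz formula. Choose coordinates so that $[0:1]\in\mathfrak l$ is not a root. We can then make $\Delta$ monic.

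Consider the points of $\{\Delta=0\}$ over which $p$ is flat, the fibre of $p$ has $\deg p-1$ distinct points, and $\zeta$ is a root of multiplicity at most two. They form an open subset, and the stated local equations hold there by Weierstrass preparation. The complement is finite over $B\times\PP^{n-1}$, and its image misses $(t_0,q(\mathfrak l))$. Choose $\sigma'(t,z)$ vanishing on this image but not at that point.

Let $\mathcal D(t,z)$ be the discriminant in $\zeta$ of the squarefree part of $\Delta$. Let $B'\to B$ be a log resolution of the ideal generated by its coefficients. Locally on $B'$ we have $\mathcal D=t_1^{e_1}\cdots t_k^{e_k}\sigma''$, with $\sigma''(t_0,\cdot)\not\equiv0$. Put $\sigma=\sigma'\sigma''$. If $\tau\not\equiv0$, then $a\pm\sqrt\tau$ are distinct roots of the squarefree part, so $\tau$ divides $\mathcal D$. Hence $\tau$ is a unit times a monomial where $\sigma\neq0$.
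\end{proof}

We then say that the family is in \emph{normal form}, and we put
$$Z=\{\sigma=0\}\subset\cX,\qquad y_2=\ell-\log|\sigma|^2 .$$
By the form of $\tau$, the set $S$ is locally $\{w=0,\ \zeta=a,\ \tau=0\}$ away from $Z$.

\section{The $C^0$-estimate for the K\"ahler-Einstein potential}

The aim of this section is the following estimate. The coefficient $2$ in \eqref{sharp} is the same on both sides, and this is what produces the optimal modulus.

\begin{proposition}\label{C0}
For every stable family over a smooth base there are $A,C$ with
\begin{equation}\label{crude}
-A\log y_1-C\le\vp_t\le C .
\end{equation}
If the family is in normal form, then also
\begin{equation}\label{sharp}
|\vp_t+2\log y_1|\le A\log y_2+C .
\end{equation}
\end{proposition}

We use two standard tools. The first is the Schwarz lemma for volume forms \cite{Kb}: a holomorphic map $f:\D^n\to X_t\setminus S$ satisfies $f^*(e^{\vp_t}\Omega_t)\le C_n\,dV$ at the origin. The second is Ko\l odziej's theorem \cite{Ko} in the following form.

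\smallskip
\noindent(K) \emph{Let $\nu=g\,\omega_\FS^k$ be a measure on $\PP^k$ with $\int\log^{k+1}(2+g)\,d\nu\le C$. There is a $\frac1m\omega_\FS$-psh function $v$ with $|v|\le C'$ and $(\frac1m\omega_\FS+dd^cv)^k\ge\nu/C'$, where $C'$ depends only on $C,k,m$.}

\begin{lemma}\label{vol}
For any projection and all $R\ge1$ we have $\int_{\{y_0\le R\}}\Omega_t\le CR^n$. Hence $\int y_0^{-n-1}\Omega_t\le C$.
\end{lemma}

\begin{proof}
Since $p$ is \'etale on $\{y_0<\infty\}$, Fatou's lemma reduces the claim to $t$ in a dense Zariski open set. Apply weak toroidalization \cite[Theorem 1.1]{ADK} to each irreducible component of $\cX$. It gives projective birational modifications $X'$ of the component and $B''$ of $B$, both smooth, and a toroidal morphism $(X',D')\to(B'',D'')$. Here $D'$ and $D''$ are simple normal crossing divisors, $D'$ contains the preimage of $S$, and $X'\setminus D'$ embeds in $\cX$.

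The pair $(\cX\times_BB'',\pi^*D'')$ is semi-log canonical \cite[Chapter 4]{K3}. Hence the $s_i$ pull back to regular sections of $(\Omega^n_{X'/B''}(\log))^{\otimes m}$. The bundle $\Omega^1_{X'/B''}(\log)$ is locally generated by logarithmic differentials of rational functions. By compactness, a general fibre is therefore covered by boundedly many sets on each of which
$$\Omega_t\le C\,|d\log f_1\wedge\dots\wedge d\log f_n|^2,$$
where the $f_j$ belong to a fixed finite list of rational functions on $X'$.

Each $f$ in the list satisfies a nontrivial equation $\sum_ka_k(t,x)f^k=0$, where the $a_k$ are homogeneous polynomials in $x$ of a common degree. By \eqref{remez} there is a set $G\subset\PP^n$, of volume at most $Ce^{-cC'R}$, off which every nonzero $a_k(t,\cdot)$ satisfies $e^{-C'R}\sup|a_k|\le|a_k|\le\sup|a_k|$. Since $\Omega\le e^{Cy_0}\chi^n$, for large $C'$ the set $G\cap\{y_0\le R\}$ has bounded $\Omega_t$-mass.

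The two largest terms of the equation for $f$ are comparable. So, off $G$, the function $\log|f|$ takes values in a bounded number of intervals of length $CR$. Wherever the form above is nonzero, the map $(f_1,\dots,f_n)$ has bounded multiplicity. The area formula now gives the bound $CR^n$. The second claim follows by summing over dyadic $R$.
\end{proof}

\begin{proof}[Proof of \eqref{crude}]
The function $M(x)=\max_{p(\xi)=x}\vp_t(\xi)$ extends to a $\chi$-psh function on $\PP^n$. The Schwarz lemma bounds it above on a fixed ball away from the branch locus. By compactness of normalized $\chi$-psh functions, $M\le C$ everywhere.

Let $A_0=2n+2$. The density $g$ of $p_*(y_0^{-A_0}\Omega_t)$ satisfies $\log(2+g)\le Cy_0$. Lemma \ref{vol} and (K) give a uniformly bounded $\chi$-psh function $v$ on $\PP^n$ with
\begin{equation}\label{v}
\chi_v^n\ge c\,y_0^{-A_0}\,p_*\Omega_t .
\end{equation}
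Then \eqref{sub} applies to $-A_0\log y_0+v/2-C$, so $\vp_t\ge-A_0\log y_0-C$.

A change of projection changes $\vp_t$ by a bounded function. Given $\xi\in\cX\setminus S$, a general projection is \'etale over the image of $\xi$. By noetherianity, there are finitely many projections for which the sets $\{\Delta\circ p=0\}$ intersect exactly in $S$ near $X_{t_0}$. The minimum of their weights is comparable to $y_1$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{sharp}]
Let $\zeta_1,\dots,\zeta_d$ be the roots of $\Delta(t,z,\cdot)$, and put
$$g_i=\prod_{j\ne i}(\zeta-\zeta_j),\qquad\Lambda=\sum_i|g_i|,\qquad y_*=\ell-\log(\Lambda/|x|^{d-1}).$$
The function $\Lambda$ is continuous and semialgebraic, and $\log\Lambda$ is psh in $x$. So $y_*$ has the properties of a weight of the set of multiple roots. We first prove
\begin{equation}\label{ystar}
\vp_t\ge-2\log y_*-A_0\log y_2-C .
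\end{equation}

The function $y_0$ is bounded near $[0:1]$. Elsewhere we work in the charts of $\PP^{n-1}$ where a largest coordinate of $z$ equals $1$, so that $\zeta$ is bounded. Assume $\sigma(t,z)\neq0$. Order the roots by increasing distance from $\zeta$, and let $\varrho=|\zeta-\zeta_3|$. There is no triple root off $Z$, so $\varrho\ge e^{-Cy_2}$ by \L ojasiewicz. Consequently there is $C_1$ such that $y_0\le C_1y_2$ at all points of the line $\{z\}\times\C$ whose distance from every root is at least $\varrho/(16d)$.

It remains to study points of the region $\mathcal N=\{|\zeta-\zeta_1|\le\varrho/(16d)\}$. Write $p_*\Omega_t=H\,|dz\wedge d\zeta|^2$. Then $\log H$ is psh off $\{\Delta=0\}$. In the charts of Lemma \ref{normal}, the sheaf $\omega_{\cX/B}$ is generated by $dz\wedge d\zeta/w$, so $|\Delta|H$ is locally bounded. Hence $|\zeta'-\zeta_1||\zeta'-\zeta_2|H(z,\zeta')$ is subharmonic in the disc $|\zeta'-\zeta|<\varrho$. One of the annuli
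$$\varrho/8<|\zeta'-\zeta|<\varrho/4,\qquad\varrho/2<|\zeta'-\zeta|<3\varrho/4$$
has distance at least $\varrho/16$ from all the roots. Averaging over it gives
\begin{equation}\label{lam}
y_2^{-A_0}H(z,\zeta)\le\frac{C\lambda(z)}{|\zeta-\zeta_1||\zeta-\zeta_2|}\quad\text{on }\mathcal N,
\end{equation}
where $\lambda$ is the density of the push-forward by $q$ of the restriction of $y_2^{-A_0}p_*\Omega_t$ to $\{y_0\le C_1y_2,\ |\zeta|\le C|z|\}$.

On that set $\log(2+\lambda)\le Cy_2$ and $y_2^{-n-1}\le Cy_0^{-n-1}$. By Lemma \ref{vol}, (K) applies to $\lambda$ on $\PP^{n-1}$ and gives a bounded potential $v_1$. For large $C$, the function
$$v'=\max\Big(v_1(z)+\frac1m\log\frac{|z|^2}{|x|^2},\,-C\Big)$$
is bounded and $\chi$-psh on $\PP^n$, and $\chi_{v'}^{n-1}\ge c\,q^*\lambda$ on $\mathcal N$. If $n=1$, then $\lambda$ is a bounded constant and we take $v'=0$.

Let $\omega'=\frac14\chi+dd^c(-2\log y_*)\ge0$. By \eqref{hess}, for large $\ell$, we have on $\mathcal N$
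$$\omega'\ge y_*^{-2}(dd^c\log\Lambda+d\log\Lambda\wedge d^c\log\Lambda)=y_*^{-2}\,dd^c\Lambda/\Lambda .$$
Also $\Lambda\le d|g_1|$ and $|\partial_\zeta g_2/g_2|\ge1/(2|\zeta-\zeta_1|)$ on $\mathcal N$. Therefore
$$\frac{\Lambda_{\zeta\bar\zeta}}\Lambda\ge\frac{|g_2|}{4d|g_1|}\Big|\frac{\partial_\zeta g_2}{g_2}\Big|^2\ge\frac1{16d\,|\zeta-\zeta_1||\zeta-\zeta_2|}.$$
With \eqref{lam}, this gives $\omega'\wedge\chi_{v'}^{n-1}\ge c\,y_*^{-2}y_2^{-A_0}p_*\Omega_t$ on $\mathcal N$, off a proper analytic subset. Outside $\mathcal N$ we have $y_0\le C_1y_2$, so \eqref{v} gives the same lower bound for $\chi_v^n$. The function
$$u=-2\log y_*-A_0\log y_2+\tfrac14(v+v')-C$$
satisfies $\chi_u\ge\omega'+\frac14\chi_v+\frac14\chi_{v'}$. For large $C$ it therefore satisfies \eqref{sub}, and \eqref{ystar} follows.

Near a point of $S\setminus Z$, the set $\{\Lambda\circ p=0\}$ coincides with $S$. Thus it is contained in $S\cup S'$, where $S'$ is closed and $S\cap S'\subset Z$. If $y'$ is a weight of $S'$, then $y_*\le C\max(y_1,y')$ and $\min(y_1,y')\le Cy_2$. So at every point either $y_*\le Cy_1$ or $y_1\le Cy_2$. Use \eqref{ystar} in the first case and \eqref{crude} in the second.
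\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{sharp}]
Fix a ball $U\subset\PP^{n-1}$ such that $\sigma\neq0$ near $\{t_0\}\times\overline U$. We first show that
\begin{equation}\label{neck}
\vp_t\le-2\log y_1+C\qquad\text{over }q^{-1}(U).
\end{equation}
By \eqref{crude} we need only consider points near $S$. There, finitely many charts present the fibres as $\{w_1w_2=\tau(t)\}$ times a ball, and $\Omega$ is comparable to $|dw_1/w_1\wedge dz|^2$. At a point with $y_1=T$ large, $|w_1|,|w_2|\le e^{-cT}$. The disc $\xi\mapsto(w_1e^{cT\xi/2},w_2e^{-cT\xi/2})$, $|\xi|<1$, stays in the chart. Apply the Schwarz lemma to its product with a polydisc in $z$. This gives $e^{\vp_t}T^2\le C$, which is \eqref{neck}.

We propagate \eqref{neck} along the double locus. Let $\xi\in X_t$ with $\Delta(\xi)\neq0$, and put $T=y_1(\xi)$. We may assume $T\ge C_2y_2(\xi)$ with $C_2$ large, since otherwise \eqref{crude} suffices. Then $\xi$ is within $e^{-cT}$ of an irreducible component $\cW$ of $S$ which is not contained in $Z$. By Lemma \ref{normal}, $D_\cW=\pi(\cW)$ is either $B$ or one of the divisors $\{t_j=0\}$. Moreover
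$$\{\Delta\circ p=0\}\cap\pi^{-1}(D_\cW)=\cW\cup\cR,$$
where $\cR$ is closed and $\cW\cap\cR\subset Z$, because the left side is smooth along $\cW\setminus Z$. Let $y'$ be a weight of $\cR$. The last inclusion gives $y'(\xi)\le Cy_2(\xi)$.

Let $l$ be a linear form of norm one with $|l(z)|=|z|$ at $p(\xi)$. There is a constant $\delta$, with $|\delta|\le Ce^{-cT}$, such that the hypersurface
$$\Gamma=\{\Delta(t,z,\zeta)=\delta\,l(z)^d\}\subset\PP^n$$
contains $p(\xi)$. It is finite over $\PP^{n-1}$ and lies in $\{|\zeta|\le C|z|\}$. Since $t$ is within $Ce^{-cT}$ of $D_\cW$, every point of $X_t$ over a small neighbourhood of $\Gamma$ satisfies $y_1\ge cT$ or $y'\ge cT$. Put $\epsilon=C_3T^{-1}\log T$, with $C_3$ large, and
$$M(x)=\max_{p(\eta)=x}(\vp_t-\epsilon y')(\eta),\qquad M_1(z)=\max\{M(x):x\in\Gamma,\ q(x)=[z]\}.$$
Here $M$ is extended across the branch locus as a $C\chi$-psh function. By \eqref{neck} when $y_1\ge cT$, and by \eqref{crude} when $y'\geq cT$, we have $M_1\le-2\log T+C$ on $U$.

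The maximum of a psh function over the roots of a monic polynomial is psh. So $M_1$ differs by a uniformly bounded amount from a $C\omega_\FS$-psh function on $\PP^{n-1}$. It follows that $M_1\le-2\log T+C$ everywhere. Hence
$$\vp_t(\xi)\le-2\log T+C+C\frac{\log T}Ty_2(\xi)\le-2\log T+C\log y_2(\xi)+C,$$
since $y_2(\xi)\le T$. This completes the proof of Proposition \ref{C0}.
\end{proof}

\section{Level sets of the weights}

In this section we bound the Monge-Amp\`ere mass of log-log potentials near the branch locus. The family is in normal form, and $s,t$ are two points near $t_0$. From now on we take
$$y_2=\ell-\log|Q|^2,\qquad Q(z)=\sigma(s,z)\sigma(t,z).$$
This is a single function on $\PP^n$, and \eqref{sharp} holds with it on both $X_s$ and $X_t$. On either fibre put
$$u_*=-\log y_0-\log y_1-\log y_2,\qquad\omega_*=(3\kappa+1)\chi+dd^cu_*,\qquad\gamma=\tfrac1{10}.$$

\begin{proposition}\label{mass}
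Let $Y$ be one of the functions $y_0y_2^{\gamma/2}$, $y_1$, $y_2$. Then for all $T>0$,
$$\int_{\{Y\ge T\}}\omega_*^n\le\frac CT,\qquad\int\log_+(Y/T)\,\omega_*^n\le\frac CT .$$
\end{proposition}

\begin{proof}
We claim that for $\{i,j\}=\{0,2\}$ and $R\ge1$,
\begin{equation}\label{weak}
\int_{\{y_i\ge R\}}y_j^\gamma\,\omega_*^n\le C/R .
\end{equation}
The case $R=1$ extends this to all $R>0$. It implies the first inequality for $y_2$, and for $y_1\le Cy_0$. For $y_0y_2^{\gamma/2}$, split according to $2^k\le y_2<2^{k+1}$. The $k$-th piece has mass at most $C2^{-k\gamma/2}/T$. The second inequality follows from the first by integration.

To prove \eqref{weak} we use that $u_*$ has self-bounded gradient, as in Donnelly and Fefferman \cite{DF}. Indeed, by \eqref{hess},
$$d\log y_j\wedge d^c\log y_j\le\omega_*,\qquad du_*\wedge d^cu_*\le3\omega_* .$$
Define
$$\beta=R^{-1}\big(1-\log(e^{-y_i}+e^{-R})\big),\qquad\theta=\kappa R^{-1}\chi-dd^c\beta\ge0 .$$
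These are smooth, $0<\beta\le2\min(1,y_i/R)$, and $\beta\ge1$ on $\{y_i\ge R\}$. In $u_*$ and in $w=y_j^\gamma$, temporarily replace each weight $y$ by $-\log(e^{-y}+\eta)$. Then everything is smooth on a resolution of the fibre, and the inequalities above still hold.

Let $\Theta$ be a product of $n-1$ of the forms $\omega_*,\chi,\theta$, and let $k\ge2$. Put
\begin{align*}
I&=\int\beta^kw\,\omega_*\wedge\Theta,&I_1&=\int\beta^{k-2}w\,d\beta\wedge d^c\beta\wedge\Theta,\\
I_\chi&=\int\beta^kw\,\chi\wedge\Theta,&I_\theta&=\int\beta^{k-1}w\,\theta\wedge\Theta .
\end{align*}
Integration by parts and the Cauchy-Schwarz inequality give
$$I\le CI_\chi+k\sqrt{3II_1}+\sqrt3\,\gamma I,\qquad(k-1)I_1\le I_\theta+\gamma\sqrt{II_1}.$$
The second inequality yields $\sqrt{I_1}\le\sqrt{I_\theta}+\gamma\sqrt I/(k-1)$. Since $3\sqrt3\,\gamma<1$, the first then yields $I\le C(I_\chi+I_\theta)$. Apply this $n$ times, starting with $k=n+1$, and let $\eta\to0$. By Fatou's lemma,
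$$\int_{\{y_i\ge R\}}y_j^\gamma\,\omega_*^n\le C\sum_{l=0}^n\int_{\PP^n}\beta\,y_j\,\theta^l\wedge\chi^{n-l}.$$

The term $l=0$ is at most $CR^{-1}\int y_iy_j\chi^n\le C/R$. Let $D_j$ be the divisor of the polynomial defining $y_j$. For $l\ge1$, the Poincar\'e-Lelong formula gives
$$\int y_j\,\theta^l\wedge\chi^{n-l}\le\frac\kappa R\int y_j\,\theta^{l-1}\wedge\chi^{n-l+1}+C\int_{D_j}\beta\,\theta^{l-1}\wedge\chi^{n-l}.$$
The last integral is at most $CR^{1-l}$ if $l\ge2$, and at most $2R^{-1}\int_{D_j}y_i\chi^{n-1}$ if $l=1$. By induction on $l$, it remains to bound $\int_{D_j}y_i\chi^{n-1}$.

By Crofton's formula, this integral is a multiple of the average over lines $\mathfrak l$ of $\sum_{x\in\mathfrak l\cap D_j}y_i(x)$. That sum is at most $C-\log|\operatorname{Res}(\Delta|_{\mathfrak l},Q|_{\mathfrak l})|^2$. The polynomials $\Delta$ and $Q$ have no common factor, since $\Delta$ is monic in $\zeta$ and $Q$ does not involve $\zeta$. So the resultant is a nonzero section on the Grassmannian, and it depends continuously on $(s,t)$. The average is therefore bounded.
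\end{proof}

\section{Modulus of continuity for stable families}

We now compare the variational problems on two nearby fibres.

\begin{proposition}\label{conti}
For a family in normal form and $s,t$ near $t_0$,
$$|\psi(s)-\psi(t)|\le C\varpi(|s-t|).$$
Moreover, as $t\to s$, the functions $\vp_t\circ\Phi^{-1}$ converge to $\vp_s$ in measure on compact subsets of $X_s\cap\{\Delta\ne0\}$.
\end{proposition}

\begin{proof}
Put $T=c_0|\log|s-t||$, where $c_0$ is a small constant. We may assume that $T$ is large. On each of the two fibres define
$$\check\vp=-2\log y_1-A\log y_2-C_1,\qquad\hat\vp=\check\vp-A'\log(2y_0/T),\qquad A'=4A/\gamma .$$
Choose $\ell$ so that $\chi_{\check\vp},\chi_{\hat\vp}\ge\chi/2$. Both forms are at most $C\omega_*$. By \eqref{sharp} we can then choose $C_1$ so that
$$\check\vp\le\vp,\qquad\vp-\hat\vp\le A'\log\big(Cy_0y_2^{\gamma/2}/T\big).$$
Proposition \ref{mass} and the comparison principle \eqref{comp} give
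\begin{equation}\label{cost}
\int(\vp-\hat\vp)_+\,\chi_{\hat\vp}^n\le\frac CT,\qquad\int_{\{y_0>T/2\}}e^{\vp}\Omega\le\int_{\{\hat\vp<\vp\}}\chi_{\hat\vp}^n\le\frac CT .
\end{equation}

\emph{Step 1. A modification of $\vp_s$.} Let $P$ be the largest $\chi$-psh function on $X_s$ below $\min(\vp_s,\hat\vp_s)$. It is at least $\hat\vp_s-A'\log T$, so $P\in\cE^1$. By \cite[Lemma 3.7]{DDL},
$$\chi_P^n\le\mathbf 1_{\{P=\vp_s\}}\chi_{\vp_s}^n+\mathbf 1_{\{P=\hat\vp_s\}}\chi_{\hat\vp_s}^n .$$
Hence $\psi(s)-E_s(P)\le C/T$, by \eqref{concave} and \eqref{cost}. Put $u_s=\max(P,\check\vp_s)$. Then
\begin{equation}\label{us}
u_s\le\vp_s,\qquad E_s(u_s)\ge\psi(s)-C/T,\qquad0\le u_s-\check\vp_s\le A'\log T,
\end{equation}
and $u_s=\check\vp_s$ on $\{y_0\geq T/2\}$.

\emph{Step 2. Transfer to $X_t$.} Let $\Phi$ be given by Lemma \ref{transport} with $R=T$, and let $\epsilon=T^{-2}$. The functions $y_2$ and the form $\chi$ are preserved by $\Phi$. So if $c_0$ is small, then over $U_T$
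$$\chi_{\check\vp_t}\ge(1-\epsilon)\Phi^*\chi_{\check\vp_s},\qquad|\check\vp_t-\check\vp_s\circ\Phi|+|\log(\Phi^*\Omega_s/\Omega_t)|\le\epsilon .$$
Define $u_t=\check\vp_t+(1-\epsilon)(u_s-\check\vp_s)\circ\Phi$ over $U_T$, and $u_t=\check\vp_t$ elsewhere. The added term has compact support over $U_T$, and $\chi_{u_t}\ge(1-\epsilon)\Phi^*\chi_{u_s}$ there. Hence $u_t\in\cE^1$. The equality in \eqref{concave}, together with \eqref{us}, gives
\begin{equation}\label{en}
E_t(u_t)-E_t(\check\vp_t)\ge(1-\epsilon)^{n+1}\big(E_s(u_s)-E_s(\check\vp_s)\big)\ge E_s(u_s)-E_s(\check\vp_s)-C/T .
\end{equation}
Over $U_T$ we have $|u_t-u_s\circ\Phi|\le C/T$. On the rest of $X_t$ we have $y_0>T/2$ and $u_t\le\vp_t$. So by \eqref{cost} and \eqref{us},
\begin{equation}\label{tot}
\int e^{u_t}\Omega_t\le V+C/T .
\end{equation}

\emph{Step 3. The energy of $\check\vp$.} Let $\check\vp^T\geq\check\vp$ be obtained from $\check\vp$ by replacing $y_j$ with $y_j^T=-\log(e^{-y_j}+e^{-T})$ for $j=1,2$. It is $\chi$-psh, and
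$$0\le\log(y_j/y_j^T)\le e^{-T/2}+\log_+(4y_j/T).$$
By \eqref{concave} and Proposition \ref{mass}, $0\le E(\check\vp^T)-E(\check\vp)\le C/T$ on both fibres.

Now $E(\check\vp^T)$ is the integral over the fibre of a smooth form defined near $X_{t_0}$ in $\PP^N$. With $Q$ kept fixed, this form depends smoothly on the base point, and its first derivatives in all variables are at most $e^{CT}$. By \eqref{holder}, the two integrals differ by at most $e^{CT}|s-t|^c$, which is at most $1/T$ if $c_0$ is small. Therefore
\begin{equation}\label{model}
|E_t(\check\vp_t)-E_s(\check\vp_s)|\le C/T .
\end{equation}

\emph{Step 4. Conclusion.} By \eqref{var} and \eqref{us}--\eqref{model},
$$\psi(t)\ge\cF_t(u_t)\ge\psi(s)-C/T .$$
Exchanging $s$ and $t$ proves the first assertion. It follows that $\cF_s(u_s)$ and $\cF_t(u_t)$ are both within $C/T$ of their maxima. Applying \eqref{var} on both fibres, we get
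$$\int_{X_t\cap p^{-1}U_T}\big(e^{\vp_t/2}-e^{\vp_s\circ\Phi/2}\big)^2\,\Omega_t\le C/T .$$
This proves the second assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

There is a surjection $f:B\to\Mb_\KSB$, from a finite disjoint union of smooth projective varieties, which is induced by a stable family \cite{K1,K3}. Fix $t_0\in B$ and a projection as in Lemma \ref{normal}.

The symbol $\langle s_0,\dots,s_n\rangle$ is a local frame of the Deligne pairing $\langle L,\dots,L\rangle$, which is a power of the CM bundle. For the metric on $L$ given by $\Omega$ its norm is constant, because this metric and the sections $s_i$ are pulled back from $\PP^n$. By the change of metric formula \cite{Z,BG}, $\vp_\WP\circ f$ is a positive multiple of $\psi$ plus a smooth function.

By Proposition \ref{conti} and compactness, $\vp_\WP\circ f$ has modulus $C\varpi$ on the preimage in $B'$ of a closed ball around $t_0$. Apply Lemma \ref{descent} first to $B'\to B$ and then to $f$. This proves the estimate. The first of these steps also shows that $\psi$ has modulus $C\varpi$ locally on any smooth base.

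Where the fibres are smooth, $\omega_\WP$ is a positive multiple of $\pi_*(\chi+dd^c\vp)^{n+1}$ by \cite{Sch}. Since $\chi^{n+1}=0$,
\begin{equation}\label{wp}
\omega_\WP=c\,dd^c\psi .
\end{equation}

For optimality, take a family of curves over a disc which acquires one node, and multiply it by a fixed canonically polarized manifold of dimension $n-1$. By \cite{Ma} and \eqref{wp}, $dd^c\psi\ge c\sqrt{-1}\,dt\wedge d\bar t/(|t|^2|\log|t||^3)$. Jensen's formula gives
$$\frac1{2\pi}\int_0^{2\pi}\psi(re^{i\vartheta})\,d\vartheta-\psi(0)\ge\frac c{|\log r|}.$$
The map to the moduli space is Lipschitz, so no smaller modulus is possible. \qed

\section{Proof of Theorem \ref{main2}}

The following mean value inequality turns the oscillation of the potential into a pointwise bound.

\begin{lemma}\label{mean}
Let $\omega_\WP=\sqrt{-1}\,G\,dt\wedge d\bar t=dd^c\Psi$ for a smooth family of canonically polarized $n$-folds over the unit disc. Then
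$$G(0)\le C_n\int_{|t|<1/2}G\le C_n'\operatorname{osc}\Psi .$$
\end{lemma}

\begin{proof}
Let $\mu$ be the harmonic Kodaira-Spencer form of $\partial_t$, and let $\mathrm H$ denote harmonic projection. Put $\nu_k=\mathrm H(\mu^{\wedge k})$ and $N_k=\|\nu_k\|^2_{L^2}$. Then $N_1=G$ and $N_{n+1}=0$. Off a discrete set, $R^k\pi_*\Lambda^kT_{\cX/\D}$ is locally free and commutes with base change, and $\nu_k$ is a holomorphic section of it. There the curvature formula \cite[Theorem V]{Sch} (see also \cite{TY}) gives
$$\partial_t\partial_{\bar t}N_k\ge c\|\mathrm H(\mu^*\nu_k)\|^2-C\|\mathrm H(\mu\wedge\nu_k)\|^2,$$
where $\mu^*$ is the adjoint of $\mu\wedge$ and the constants depend only on $n$. We have $\mathrm H(\mu\wedge\nu_k)=\nu_{k+1}$ and $\langle\mu^*\nu_k,\nu_{k-1}\rangle=N_k$. Hence
\begin{equation}\label{toda}
\partial_t\partial_{\bar t}N_k\ge cF_k-CN_{k+1},\qquad F_k=N_k^2/N_{k-1}.
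\end{equation}
Here $F_k=0$ if $N_{k-1}=0$, in which case $N_k=0$ too. The functions $N_k$ and $F_k$ are locally bounded, so \eqref{toda} holds on the whole disc in the sense of distributions.

Let $0\le\beta\le1$ be a cutoff supported in $|t|<1/2$ and equal to $1$ on $|t|\le1/4$. Put $I_k=\int\beta^{4k}N_k$. Testing \eqref{toda} against $\beta^{4k+4}$ gives $\int\beta^{4k+4}F_k\le C(I_k+I_{k+1})$. By Cauchy-Schwarz,
$$I_k^2\le I_{k-1}\int\beta^{4k+4}F_k\le CI_{k-1}(I_k+I_{k+1}).$$
Since $I_{n+1}=0$, descending induction gives $I_k\le CI_{k-1}$ for $2\le k\le n$. So $I_k\le CI_1$ for all $k\geq1$.

By \eqref{toda}, $\partial_t\partial_{\bar t}N_k\ge-CN_{k+1}$. The essential supremum of $N_k$ on a disc inside $|t|<1/4$ is therefore at most $C$ times the sum of $I_k$ and the essential supremum of $N_{k+1}$ on a slightly larger disc. A second descending induction gives $N_1(0)\le CI_1$. The last inequality of the lemma follows by integrating by parts against a cutoff.
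\end{proof}

Now let $t\notin D$ be near the given point. For $j\le k$, put $T=|\log|t_j||$. Consider the disc obtained by replacing $t_j$ with $t_je^{T\xi/2}$, $|\xi|<1$, and keeping the other coordinates fixed. It avoids $D$ and has diameter at most $2e^{-T/2}$. By Section 6, the oscillation of $\psi$ on it is at most $C/T$. Lemma \ref{mean} and \eqref{wp} give
$$T^2\,\|t_j\partial_{t_j}\|^2_\WP\le C/T .$$
For $j>k$, a disc of fixed radius gives $\|\partial_{t_j}\|_\WP\le C$. A semipositive hermitian matrix is bounded by a dimensional multiple of its diagonal. This proves Theorem \ref{main2}. \qed

\section{Proof of Theorem \ref{main3}}

The upper bound for $d_\WP$ will follow from Theorem \ref{main2}. We must also show that $d_\WP$ separates boundary points. For this we transport bounded pluricanonical forms along short paths. In this section, norms of sections are taken with respect to the K\"ahler-Einstein metric.

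\begin{lemma}\label{bergman}
Let $k\ge k_0(n)$. Suppose that $X_0$ and $X_1$ are joined, in a smooth family, by a path of Weil-Petersson length $\lambda$. Then there is a volume preserving diffeomorphism $F:X_0\to X_1$, with a unitary lift to $K^k$, which has the following property. For each $f\in H^0(X_0,K^k)$ there is $f'\in H^0(X_1,K^k)$ with
$$\|f'\|_\infty\le C\|f\|_\infty,\qquad\|F^*f'-f\|_{L^1}\le C\lambda\|f\|_\infty,$$
where $C=C(n,k)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $H^0(X,K^k)$ on one fibre $X$. We first show, by an Agmon type estimate, that for all bounded sections $f$,
\begin{equation}\label{bers}
\|\Pi f\|_\infty+\|\nabla\Pi f\|_\infty\le C\|f\|_\infty .
\end{equation}
Fix $x\in X$ and put $w=e^{-r\,d(x,\cdot)}$. By the Bishop-Gromov inequality we can choose $r=r(n)$ so that $\int w^2\le C\operatorname{vol}B(x,1)$. Let $h=\Pi f$. By the Bochner-Kodaira formula, $\Box\ge k-1$ on $K^k$-valued $(0,1)$-forms. Solve $\Box\alpha=h\,\dbar w^2$. Then $\Pi(w^2h)=w^2h-\dbar^*\alpha$. With $\mathsf D=\dbar+\dbar^*$ and $L^2$ norms, we have the identity
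$$\|\mathsf D(\alpha/w)\|^2=\operatorname{Re}\langle\Box\alpha,\alpha/w^2\rangle+\|[\mathsf D,1/w]\alpha\|^2 .$$
The left side is at least $(k-1)\|\alpha/w\|^2$. The right side is at most $Cr\|wh\|\,\|\alpha/w\|+Cr^2\|\alpha/w\|^2$. For large $k$ this gives $\|\alpha/w\|+\|\dbar^*\alpha/w\|\le C\|wh\|$. Hence
$$\|wh\|^2=\langle f,\Pi(w^2h)\rangle\le C\|wf\|\,\|wh\| .$$
So the mean of $|h|^2$ over $B(x,1)$ is at most $C\|f\|^2_\infty$. The same bound holds for the mean of $|\nabla h|^2$ over $B(x,1/2)$, by integration by parts. Both $u=|h|$ and $u=|\nabla h|$ satisfy $\Delta_Xu\ge-Cu$, where $\Delta_X$ is the Laplacian \cite[\S2]{DS}. The mean value inequality under a lower Ricci bound \cite{SC} now gives \eqref{bers}.

Let $F$ be the flow of the horizontal lift of the path, in the sense of \cite{Sch}. Lift it to $K^k$ by parallel transport for the Chern connection on the total space. The contraction of the curvature with a horizontal vector vanishes on the fibres. So the flow preserves the fibrewise K\"ahler form, hermitian metric and connection. Only the complex structure varies, and its derivative is given by the harmonic Kodaira-Spencer form $\mu$.

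We thus obtain a smooth family of projections $\Pi_\tau$ in a fixed Hilbert space, and $|\dot\dbar h|\le C|\mu||\nabla h|$. Put $\mathsf Q=\dot\Pi\Pi=(1-\Pi)\dot\Pi$, so that $\dot\Pi=\mathsf Q+\mathsf Q^*$. Differentiating $\dbar\Pi=0$ gives $\dbar\mathsf Qf=-\dot\dbar\Pi f$. Since $\mathsf Qf$ is orthogonal to the holomorphic sections, the spectral gap and \eqref{bers} give
$$\|\mathsf Qf\|_{L^2}\le C\|\mu\|_{L^2}\|f\|_\infty .$$
As $\mathsf Q=(1-\Pi)\mathsf Q$, it follows from \eqref{bers} that
$$|\langle\dot\Pi f,g\rangle|\le C\|\mu\|_{L^2}\big(\|f\|_\infty\|g\|_{L^2}+\|f\|_{L^2}\|g\|_\infty\big)\le CV^{1/2}\|\mu\|_{L^2}\|f\|_\infty\|g\|_\infty .$$
Integrate along the path and take $f'=\Pi_1f$. This proves the lemma, with the factor $V^{1/2}$ included in the second constant.
\end{proof}

Here and below, constants are allowed to depend on the fixed volume $V$.

Removing a proper analytic subset from $\cM^\circ$ changes neither $d_\WP$ nor the completion. So we may choose a smooth projective variety $B$ and a generically finite surjection $\phi:B\to\Mb^\nu$, induced by a stable family, with the following properties. The map $B^\circ=\phi^{-1}(\cM^\circ)\to\cM^\circ$ is finite and \'etale, the fibres over $B^\circ$ are smooth, and $D=B\setminus B^\circ$ is a simple normal crossing divisor. For a stable variety $X$, let $(X^\nu,D_X)$ be its normalization together with the conductor.

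\begin{proposition}\label{sep}
Let $a_i,b_i\in\cM^\circ$ converge to $a,b\in\Mb^\nu$, and suppose that $d_\WP(a_i,b_i)\to0$. Then $(X_a^\nu,D_{X_a})\cong(X_b^\nu,D_{X_b})$.
\end{proposition}

\begin{proof}
Lift short paths from $a_i$ to $b_i$ to $B^\circ$. After passing to a subsequence, we may regard $a_i\to a$ and $b_i\to b$ as points of $B$. Let $k$ be a large multiple of $m$. Near $X_a$, choose sections $f_0,\dots,f_M$ of $L^{k/m}$ which vanish on $S$ and embed $X_a\setminus S$ in $\PP^M$. By \eqref{crude}, $|f_j|^2\le Ce^{-cy_1}y_1^{kA}\le C$.

Lemma \ref{bergman} gives uniformly bounded holomorphic sections $f_j'$ on $X_{b_i}$. Since $\vp\le C$, they are also bounded for the metric given by $\Omega$. So a subsequence converges to sections $f_j'$ on $X_b$.

In unitary frames, the tuples $f$ and $f'$ are maps to $\C^{M+1}/U(1)$. Let $\mathrm v_t=e^{\vp_t}\Omega_t$. By Lemma \ref{bergman}, for every bounded Lipschitz function $g$ on this quotient,
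$$\int g(f)\,d\mathrm v_{a_i}-\int g(f')\,d\mathrm v_{b_i}\to0 .$$
Lift the two sequences to the modifications of Lemma \ref{normal}, and pass to a subsequence again. By Proposition \ref{conti} and the bound $\vp\le C$, the integrals over compact subsets of $\{\Delta\ne0\}$ converge. No mass is lost, since every $\mathrm v_t$ has mass $V$. Hence
$$f_*\mathrm v_a=f'_*\mathrm v_b .$$

It follows that $G=[f]^{-1}\circ[f']$ is a rational map $X_b\dashrightarrow X_a$, that $G_*\mathrm v_b=\mathrm v_a$, and that $|f'|=|f|\circ G$ wherever both sides are defined. Taking $dd^c\log$ of the last identity shows that $G$ pulls back the K\"ahler-Einstein metric of $X_a$ to that of $X_b$. Thus $G^*\mathrm v_a=\mathrm v_b$. Together with $G_*\mathrm v_b=\mathrm v_a$, this shows that $G$ is birational.

On a common log resolution we have $\Omega_a/\Omega_b=e^{\vp_b-\vp_a}$. The left side is locally comparable to $\prod|z_i|^{2e_i}$, where the $e_i$ are the differences of the discrepancies for the two pairs. By \eqref{crude}, the right side and its inverse grow at most like a power of $\sum|\log|z_i||$. So all $e_i$ vanish. The two pairs are therefore crepant birational. Their log canonical divisors are ample, so they are isomorphic.
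\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\widehat\cM$ be the completion. Consider the metric $|dt|^2/(|t|^2|\log|t||^3)$ on a small punctured disc. Two points at Euclidean distance $\delta$ are joined by a path of length at most $C\varpi(\delta)^{1/2}$. Indeed, if both lie in $|t|\le2\sqrt\delta$, go radially towards the puncture and back; otherwise use the segment. By Theorem \ref{main2}, $\phi|_{B^\circ}$ therefore extends to a map $\hat\phi:B\to\widehat\cM$ with modulus of continuity $C\varpi^{1/2}$. Its image is compact and dense, so it is onto.

We claim that $\hat\phi$ factors through $\Mb^\nu$. Let $\Gamma\subset B$ be an irreducible curve contracted by $\phi$. Take a small disc $\iota:\D\to\Gamma$ around a general point. It lies in one open stratum $\{t_1=\dots=t_k=0\}$ of $D$. Its translates $\iota_\epsilon$ by $(\epsilon,\dots,\epsilon,0,\dots,0)$ lie in $B^\circ$. By Theorem \ref{main}, $\omega_\WP$ has a continuous local potential which is pulled back from $\Mb$. Its oscillation on $\iota_\epsilon(\D)$ tends to zero with $\epsilon$. By Lemma \ref{mean}, so does the Weil-Petersson diameter of $\iota_\epsilon(\{|\xi|\le1/2\})$. Thus $\hat\phi$ is constant on $\Gamma$.

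Hence $\hat\phi$ descends to a continuous map on the Stein factorization $B_1$ of $\phi$. The finite map $B_1\to\Mb^\nu$ is open, because $\Mb^\nu$ is normal. So two points of $B_1$ with the same image are limits of pairs of points with the same image in $\cM^\circ$, and they have the same image in $\widehat\cM$. This proves the claim. We obtain a surjection $j:\Mb^\nu\to\widehat\cM$, and it has modulus $C\varpi^{1/2}$ by Lemma \ref{descent}.

Finally, suppose that $j(a)=j(b)$ with $a\ne b$. Then there are paths in $\cM^\circ$ whose lengths tend to zero and whose endpoints tend to $a$ and $b$. For each $0<r<\dist(a,b)$, all but finitely many of these paths meet the sphere of radius $r$ around $a$. By compactness and Proposition \ref{sep}, that sphere contains a point whose variety has normalization $(X_a^\nu,D_{X_a})$. So infinitely many stable varieties have this normalization.

This is impossible. A stable variety is determined by $(X^\nu,D_X)$ and an involution of the pair $(D_X^\nu,\operatorname{Diff})$. That pair is log canonical with ample log canonical divisor, so its automorphism group is finite \cite[Chapters 5 and 10]{K2}. Hence $j$ is a continuous bijection from a compact space to a metric space, and so it is a homeomorphism.
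\end{proof}

\begin{thebibliography}{SSW2}
\small
\bibitem[ADK]{ADK} D. Abramovich, J. Denef and K. Karu, \emph{Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013).
\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).
\bibitem[BG]{BG} R. Berman and H. Guenancia, \emph{K\"ahler-Einstein metrics on stable varieties and log canonical pairs}, Geom. Funct. Anal. 24 (2014).
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem[DDL]{DDL} T. Darvas, E. Di Nezza and C. H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge-Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018).
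\bibitem[DGG]{DGG} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).
\bibitem[DS]{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. 118 (1983).
\bibitem[GW]{GW} H. Guenancia and D. Wu, \emph{On the boundary behavior of K\"ahler-Einstein metrics on log canonical pairs}, Math. Ann. 366 (2016).
\bibitem[Kb]{Kb} S. Kobayashi, \emph{Hyperbolic complex spaces}, Springer, 1998.
\bibitem[K1]{K1} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).
\bibitem[K2]{K2} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[K3]{K3} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
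\bibitem[Ko]{Ko} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem[Ma]{Ma} H. Masur, \emph{The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).
\bibitem[Mo]{Mo} A. Moriwaki, \emph{The continuity of Deligne's pairing}, Int. Math. Res. Not. (1999).
\bibitem[PX]{PX} Z. Patakfalvi and C. Xu, \emph{Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. 4 (2017).
\bibitem[R1]{R1} W.-D. Ruan, \emph{Degeneration of K\"ahler-Einstein manifolds I: the normal crossing case}, arXiv:math/0303112.
\bibitem[R2]{R2} W.-D. Ruan, \emph{Degeneration of K\"ahler-Einstein manifolds II: the toroidal case}, arXiv:math/0303113.
\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).
\bibitem[Sch]{Sch} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012).
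\bibitem[SSW1]{SSW1} J. Song, J. Sturm and X. Wang, \emph{Riemannian geometry of K\"ahler-Einstein currents III: compactness of K\"ahler-Einstein manifolds of negative scalar curvature}, arXiv:2003.04709.
\bibitem[SSW2]{SSW2} J. Song, J. Sturm and X. Wang, \emph{Continuity of the Weil-Petersson potential}, arXiv:2008.11215.
\bibitem[Ta]{Ta} R. Tang, \emph{$L^\infty$-estimates of K\"ahler-Einstein potentials on stable varieties}, arXiv:2606.24481.
\bibitem[Ti]{Ti} G. Tian, \emph{Degeneration of K\"ahler-Einstein manifolds I}, Proc. Sympos. Pure Math. 54, Part 2 (1993).
\bibitem[TY]{TY} W.-K. To and S.-K. Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. 181 (2015).
\bibitem[W]{W} S. Wolpert, \emph{On obtaining a positive line bundle from the Weil-Petersson class}, Amer. J. Math. 107 (1985).
\bibitem[Z]{Z} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).
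\end{thebibliography}

\end{document}
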